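# Stability does not bound the area of embedded minimal hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently high dimension we construct properly embedded stable minimal hypersurfaces of $\mathbb R^{n+1}$, diffeomorphic to $\mathbb R^n$, whose area grows faster than any prescribed function. We also show that Euclidean area growth fails for complete embedded stable minimal hypersurfaces, and for properly immersed ones, already in $\mathbb R^8$. This dimension is optimal.

## 1. Introduction

A two-sided minimal hypersurface $M^n\to\mathbb R^{n+1}$ is *stable* if
$$Q(f):=\int_M|\nabla f|^2-|A|^2f^2\ge0\qquad\text{for all }f\in C_c^\infty(M).$$
It has *Euclidean area growth* if $\mathcal H^n(M\cap B_R)\le CR^n$ for all $R$, with area counted with multiplicity.

The curvature estimates, sheeting theorems and compactness theorems for stable hypersurfaces [SSY, SS, Be] assume an area bound. So do their extensions to weakly stable constant mean curvature hypersurfaces by Bellettini, Chodosh and Wickramasekera [BCW]. For area-minimizing boundaries the bound is automatic. It is a long-standing question whether stability is enough.

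> Must a complete, connected, embedded (or properly immersed) stable minimal hypersurface have Euclidean area growth?

Some hypothesis such as embeddedness or properness is needed, since otherwise one can take the universal cover of a Hardt–Simon leaf $S^1\times\mathbb R^{n-1}$ [HS]. The best previous results that we know are the following.

- For $n\le6$ the answer is yes, because $M$ is flat. This is due to do Carmo–Peng, Fischer-Colbrie–Schoen and Pogorelov for $n=2$ [dCP, FS, Po], Chodosh–Li for $n=3$ [CL], Chodosh–Li–Minter–Stryker for $n=4$ [CLMS], Mazet for $n=5$ [Ma], and Hong–Li–Wang for $n=6$ [HLW]. Several of these proofs first establish Euclidean growth.
- The analogous area bound for stable *nonlocal* minimal surfaces holds in every dimension (Cinti–Serra–Valdinoci [CSV]).
- Proper minimal submanifolds of sublinear height have Euclidean growth (Colding–Minicozzi [CM2]).
- Colding–Martín–Minicozzi [CMM] construct proper minimal surfaces with rapid area growth. These are either of codimension two, or unstable immersions in $\mathbb R^3$.

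We show that in high dimensions stability implies no area bound of any kind.

**Theorem A.** *There is $n_0$ such that the following holds for all $n\ge n_0$. For every nondecreasing $F:[1,\infty)\to(0,\infty)$ there is a smooth, complete, properly embedded, stable minimal hypersurface $M\subset\mathbb R^{n+1}$ with*
$$\mathcal H^n(M\cap B_R)\ge F(R)\qquad\text{for all }R\ge1 .$$
*Moreover, $M$ is the image of a hyperplane through $0$ under a diffeomorphism of $\mathbb R^{n+1}$ that preserves the distance to $0$.*

In particular $M\cap B_R$ is an $n$-disc for every $R$. Rescaling gives properly embedded stable minimal discs in $B_1$ that meet every concentric ball in a disc, and whose area in each such ball tends to infinity. So the mass hypothesis in the compactness theory cannot be deduced from stability, even for embedded discs.

A related construction finds the first dimension in which the question has a negative answer.

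**Theorem B.** *For every $n\ge7$ there are complete two-sided stable minimal hypersurfaces $M_1,M_2$ in $\mathbb R^{n+1}$, both diffeomorphic to $\mathbb R^n$, such that:*

1. *$M_1$ is embedded and has infinite area in some ball. In particular it is not proper.*
2. *$M_2$ is properly immersed, and $\mathcal H^n(M_2\cap B_R)\ge cR^n\log R$ for large $R$, with $c>0$.*

Together with the results quoted above, this shows that the answer to the question is yes exactly when $n\le6$. The same holds for intrinsic volume growth, since intrinsic and extrinsic Euclidean growth are equivalent for complete connected minimal immersions [F, Theorem 1.1].

The example $M_1$ also bears on the embedded Calabi–Yau problem. Complete embedded minimal surfaces of finite topology in $\mathbb R^3$ are proper [CM1]. The non-proper higher-dimensional examples of Aryan–McWeeney [AM] have infinite topology, whereas $M_1$ is contractible and stable.

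We do not compute $n_0$. For hypersurfaces that are both proper and embedded, we do not settle the range $7\le n<n_0$.

**Method.** The hypersurface of Theorem A is a double spiral staircase around a codimension-two axis. Each half is transverse to the rotations about the axis, and is therefore stable however tightly it winds. The same is true of the helicoid, which is unstable only because of its axis. We show that in high dimensions Hardy's inequality stabilizes the axis, provided the winding near the axis is at most logarithmic (§3). We then build barriers that wind logarithmically near the axis and arbitrarily fast away from it (§4).

Graphs in the angular variable were used in $\mathbb R^3$ by Hoffman–White [HW]. Our gradient estimate follows Korevaar [K]. The barriers superpose exponential solutions of a linearized equation, as in the theory of the KPP equation [HN]. They were suggested by the fact that our equation tends to curve shortening flow as $n\to\infty$ (compare [Pe, §6]), and that this flow has spiral solitons [Ha].

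## 2. Angular graphs

Write points of $\mathbb R^{n+1}=\mathbb C\times\mathbb R^{n-1}$ as $(z,y)$ with $z=se^{i\phi}$, and put
$$k=n-2\ge1,\qquad \tau=|y|^2/k .$$
We write $D$ for Euclidean derivatives, and $\nabla,\Delta$ for the operators on a hypersurface. A function $u$ of $x=(s,y)\in\mathbb R\times\mathbb R^{n-1}$ is *symmetric* if it depends only on $|s|$ and $|y|$. For smooth symmetric $u$ set
$$M_u=\{(se^{iu(s,y)},y)\},\qquad W=\sqrt{1+s^2|Du|^2}.$$
If $u$ is entire, then $M_u$ is the image of $\{\operatorname{Im}z=0\}$ under the norm-preserving diffeomorphism $(z,y)\mapsto(e^{iu(|z|,y)}z,y)$. Hence it is properly embedded, complete and two-sided.

The area element is $W\,dx$. For $s>0$ a unit normal is $\nu=(e_\phi-sDu)/W$, and
$$\operatorname{div}\nu=-s\,\mathcal Mu,\qquad \mathcal Mu:=s^{-2}\operatorname{div}(s^2Du/W).\tag{1}$$
If $\mathcal Mu=0$, the rotation field $se_\phi$ gives the Jacobi field $J=s/W$, so that $\Delta J+|A|^2J=0$.

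The singularity of $\mathcal M$ at $s=0$ disappears if we write $|s|=|\xi|$ with $\xi\in\mathbb R^3$. On $\mathbb R^3\times\mathbb R^{n-1}$ we have
$$\mathcal Mu=\operatorname{div}\mathbf a(\xi,Du),\qquad \mathbf a(\xi,\mathbf p)=\frac{\mathbf p}{\sqrt{1+|\xi|^2|\mathbf p|^2}} .$$
The eigenvalues of $\partial_{\mathbf p}\mathbf a$ lie in $[W^{-3},W^{-1}]$, so the comparison principle holds. The equation is invariant under $u\mapsto\pm u+c$, translations in $y$, and dilations $u\mapsto u(\lambda\,\cdot)$. For $u$ radial in $\xi$,
$$W^2=1+(x\cdot Du-y\cdot D_yu)^2+s^2|D_yu|^2.\tag{2}$$

**Lemma 1.** *For each $K>0$ there is $W_0(K)$, independent of $n$, with the following property. Let $r>0$ and $0\le\tau_0\le16r^2$. Let $u$ be a smooth symmetric solution of $\mathcal Mu=0$ near*
$$P=\{s^2\le4r^2,\ |\tau-\tau_0|\le2r^2\},$$
*with $\operatorname{osc}_Pu\le K$. Then $W\le W_0$ on $P'=\{s^2\le r^2,\ |\tau-\tau_0|\le r^2\}$.*

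*Proof.* On the half $s>0$ of $M_u$ let $\mathcal Df=\Delta f+2s^{-1}\nabla s\cdot\nabla f$ and $\sigma=1/W$. The field $s^2\nabla u$ is the tangential part of a Killing field, so $\mathcal Du=0$. Also $\Delta s\ge0$, since $|z|$ is convex. Hence
$$s\mathcal D\sigma=\Delta J-\sigma\Delta s\le0.$$

Take $\chi=\chi_0(s^2/r^2,(\tau-\tau_0)/r^2)$ for a fixed cutoff $\chi_0$, so that $0\le\chi\le1$, $\chi=1$ on $P'$, and $\chi=0$ near $\partial P$. We have $|D\tau|^2=4\tau/k$, and both $\Delta s^2$ and $\Delta\tau$ lie in $[0,4]$. Therefore $s|D\chi|+s^2|\mathcal D\chi|\le C_1$ for an absolute constant $C_1$. Put
$$\zeta=\chi+\frac{u-\sup_Pu}{2K},\qquad \eta=e^{\lambda\zeta}-1,\qquad\lambda=17K^2C_1 .$$
Then $\zeta\le1$, with $\zeta\ge\frac12$ on $P'$ and $\zeta\le0$ on $\partial P$. So $\eta W$ has a positive interior maximum, and we may assume $s\ge0$ there.

If $s=0$ at this point, then $W=1$. Otherwise $\mathcal D\sigma\le0$ gives $\mathcal D\eta\le0$, so $\lambda s^2|\nabla\zeta|^2\le C_1$. Thus
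$$\frac1{4K}>s|\nabla\zeta|\ge s\,\nabla\zeta\cdot e_\phi\ge\frac{1-\sigma^2}{2K}-C_1\sigma .$$
In both cases $W\le C(K)$ at the maximum point, and the lemma follows. ∎

**Lemma 2.** *Let $u\in H^1\cap L^\infty$ be radial in $\xi$, with $W\le W_0$, and suppose $\operatorname{div}\mathbf a(\xi,Du)=0$ weakly. Then $u$ is smooth. Its derivatives have interior bounds depending only on $W_0$, $\operatorname{osc}u$ and the domains.*

*The same bounds hold for smooth solutions, radial in $\xi$, of*
$$\operatorname{div}\mathbf a(\xi,Du)+b(t)\,u_t/W=0\quad\text{in a domain of }\mathbb R^3\times\mathbb R,\tag{3}$$
*with constants depending also on bounds for $b$ and its derivatives.*

*Proof.* The energy inequality bounds $Du$ in $L^2_{\rm loc}$. In the first case, difference quotients of $u$ along $y$-translations and along dilations solve uniformly elliptic linear equations in divergence form. The De Giorgi–Nash theorem [GT, Theorem 8.24] gives Hölder bounds for $D_yu$ and for $q=x\cdot Du$.

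For (3), put $f=-bu_t/W$ and $a=\partial_{\mathbf p}\mathbf a$. Differentiating gives
$$\operatorname{div}(aDu_t)=-\partial_t(bu_t/W),\qquad \operatorname{div}(aDq)=\operatorname{div}(fx)-2f .$$
The same theorem applies first to $u_t$ and then to $q$.

In both cases (2) now gives a Hölder bound for $W$. Schauder theory for the linear operator $\operatorname{div}(W^{-1}D\,\cdot)$ gives a $C^{1,\alpha}$ bound for $u$. The higher bounds follow by differentiating the equation. ∎

**Lemma 3.** *Let $u^-\le u^+$ be smooth entire symmetric functions with $\mathcal Mu^+\le0\le\mathcal Mu^-$. Then there is a smooth entire symmetric solution of $\mathcal Mu=0$ with $u^-\le u\le u^+$.*

*Proof.* We first solve the Dirichlet problem on $B_R\subset\mathbb R^3\times\mathbb R^{n-1}$ with boundary values $u^-$. Write $|\xi|=|x|\sin\omega$, write the boundary values as $f(\omega)$, and put $d=\log(R/|x|)$. Since $f'/(\sin\omega\cos\omega)$ is bounded, polar coordinates give
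$$|x|^2W^3\mathcal M\big(f+g(d)\big)=(1+f'^2\sin^2\omega)g''-nW^2g'+O(1+g'^2).$$
Take $g=\alpha^{-1}\log(1+\beta d)$ on $0\le d\le1/(2\alpha)$, with $\alpha$ large and then $\beta$ large. Then $g'\ge1$, $g''=-\alpha g'^2$ and $g(1/(2\alpha))\ge\operatorname{osc}f$. So on this shell $f+g$ is a supersolution, and likewise $f-g$ is a subsolution.

Replace $\mathbf a$ by $\mathbf p/\min(W,\Lambda)$, where $\Lambda$ exceeds the values of $W$ for $f\pm g$. This field is the gradient of a uniformly convex function of $\mathbf p$ with quadratic growth. The new equation has the same invariances and satisfies the weak comparison principle. Its unique $H^1$ solution $u$ with boundary values $f$ is symmetric, and is continuous by the De Giorgi–Nash theorem.

Comparison with constants and with $f\pm g$ gives
$$|u(x)-u(x')|\le C|x-x'|\qquad(x\in B_R,\ x'\in\partial B_R),$$
with $C$ independent of $\Lambda$. Comparing $u$ with its $y$-translates and its dilates gives $|D_yu|\le C$ and $|x\cdot Du|\le CR$. By (2), $W$ is bounded independently of $\Lambda$. For large $\Lambda$ we therefore have $\mathcal Mu=0$.

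By Lemma 2, $u$ is smooth in $B_R$, and by comparison $u^-\le u\le u^+$. Lemma 1 with $\tau_0=0$ and Lemma 2 give a smooth subsequential limit as $R\to\infty$. ∎

## 3. A stability criterion

The next result requires control of $u$ only near the axis.

**Proposition 4.** *For each $K$ there is $n_1(K)$ with the following property. Let $n\ge n_1$, and let $u$ be a smooth entire symmetric solution of $\mathcal Mu=0$. Suppose that for every $\tau_0>0$,*
$$\operatorname{osc}u\le K\quad\text{on }\{s^2\le\tau_0/4,\ \tau_0/2\le\tau\le2\tau_0\}.\tag{4}$$
*Then $M_u$ is stable.*

*Proof.* **Step 1: flatness at scale $|x|/k$.** Lemma 1 with $r^2=\tau_0/16$ gives $W\le W_0(K)$ on $\{s^2\le\tau/16\}$. Regard $u$ as a function of $(|s|,|y|)$. For $\ell>0$ put
$$\tilde u(\xi,t)=u\big(\ell|\xi|,\ell(k+t)\big)-u(0,\ell k).$$
This function solves (3) with $b=k/(k+t)$. It satisfies $|\tilde u|\le K$ and $W\le W_0$ on domains that exhaust $\mathbb R^4$ as $k\to\infty$.

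We claim that $\tilde u\to0$ in $C^2_{\rm loc}$ as $k\to\infty$, uniformly in $u$ and $\ell$. By Lemma 2, it suffices to show that a bounded entire solution $\bar u$ of (3), radial in $\xi$, with $b=1$ and $W\le W_0$, is constant.

The function $\bar u_t$ solves a linear elliptic equation with no zeroth-order term. It satisfies $|\bar u_t|\le W_0/|\xi|$. It is also bounded on $\{|\xi|\le1\}$, by Lemma 2 and translation invariance in $t$. If $\sup\bar u_t>0$, then a limit of $t$-translates of $\bar u$ has a $t$-derivative that attains a positive maximum. This derivative is then constant, which contradicts its decay in $\xi$. The same argument applies to $-\bar u$, so $\bar u_t=0$. The equation now says that $s^2\bar u_s/W$ is constant, and it vanishes at $s=0$. This proves the claim.

Let $U=\{|s|<10|x|/k\}$. Apply the claim at each point of $U$ with $\ell=|y|/k$. In the new variables $x\cdot D=\xi\cdot D_\xi+(k+t)\partial_t$. The $k$ principal curvatures along the spheres in the $y$ variable contribute at most $k/|y|^2$ to $|A|^2$. Hence, on $U$,
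$$|A|\le\frac{\eta k}{|x|},\qquad|x\cdot D\log W|\le\eta k,\qquad|s\,(x\cdot Du)|\le\eta|x|,\tag{5}$$
where $\eta=\eta(k,K)\to0$ as $k\to\infty$.

**Step 2: functions supported near the axis.** Let $X$ be the position vector on $M_u$, so $|X|=|x|$. Minimality gives $\operatorname{div}_{M_u}(X^T/|X|^2)\ge k/|X|^2$. This yields Hardy's inequality $\int|\nabla f|^2\ge\frac{k^2}4\int f^2/|x|^2$. By (5), for large $k$ every Lipschitz $f_1$ with compact support in $U$ satisfies
$$Q(f_1)\ge\frac{k^2}5\int_U\frac{f_1^2}{|x|^2}\,d\mathcal H^n.\tag{6}$$

**Step 3: functions supported off the axis.** Let $f_2$ be Lipschitz with compact support in $\{s\ne0\}$. Write $f_2=Jg$ and $dm=J^2d\mathcal H^n=(s^2/W)\,dx$. Since $J$ is a Jacobi field,
$$Q(f_2)=\int|\nabla g|^2\,dm .$$
On $\mathbb R^n$ we have
$$\operatorname{div}\Big(\frac{s^2}W\frac x{|x|^2}\Big)=\frac{s^2}{W|x|^2}\,(n-x\cdot D\log W).$$
Multiply by $g^2$ and integrate over $U$. There is no boundary term, because $U$ is a cone.

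The vector $x$ corresponds to a tangent vector of $M_u$ of length $(|x|^2+s^2(x\cdot Du)^2)^{1/2}$. So (5) gives
$$(n-\eta k)\int_U\frac{g^2}{|x|^2}\,dm\le2\sqrt{1+\eta^2}\int_U\frac{|g||\nabla g|}{|x|}\,dm .$$
By Cauchy–Schwarz, for large $k$,
$$Q(f_2)\ge\frac{k^2}5\int_U\frac{f_2^2}{|x|^2}\,d\mathcal H^n.\tag{7}$$

**Step 4: patching.** A point has zero capacity, so it suffices to consider $f\in C_c^\infty(M_u\setminus\{0\})$. Let $\vartheta$ be the function of $k|s|/|x|$ that equals $0$ on $[0,1]$, equals $\pi/2$ on $[9,\infty)$, and is linear in between. Then $|\nabla\vartheta|\le k/(5|x|)$, and $\nabla\vartheta$ vanishes outside $U$. With $f_1=f\cos\vartheta$ and $f_2=f\sin\vartheta$, (6) and (7) give
$$Q(f)=Q(f_1)+Q(f_2)-\int|\nabla\vartheta|^2f^2\ge\Big(\frac15-\frac1{25}\Big)k^2\int_U\frac{f^2}{|x|^2}\,d\mathcal H^n\ge0.\qquad∎$$

## 4. The barriers

Put $\varepsilon=1/k$ and $L=1+\tau$. Fix any sequence with
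$$\mu_1=\mu,\qquad0<\mu_{j+1}\le\mu_j/2 .$$
We assume $\varepsilon,\mu\le1/400$. In this section the positive constants $c,C$, and those in $O(\cdot)$, are absolute. In particular, they do not depend on $n$ or on the sequence.

### 4.1 The equation

We describe the barriers in the form $s^2=V(\phi,\tau)$ with $V_\phi<0$. Let $\Phi=s^2-V$ and $t=|y|$. In the frame $(e_s,e_\phi,e_t)$,
$$D\Phi=(2s,\,-V_\phi/s,\,-2\varepsilon tV_\tau),\qquad N:=V|D\Phi|^2=4V^2+V_\phi^2+4\varepsilon\tau VV_\tau^2 .$$
The normal in (1) is $\nu=D\Phi/|D\Phi|$. The mean curvature $\operatorname{div}\nu$ is a positive multiple of $H[V]:=\frac12\big(\operatorname{tr}D^2\Phi-D^2\Phi(\nu,\nu)\big)$. Using $D^2\phi(e_s,e_\phi)=-s^{-2}$, one finds
$$H[V]=1-V_\tau+\varepsilon E_1+E_2,\tag{8}$$
where
$$E_1=\frac{4\tau VV_\tau^2-(4V^2+V_\phi^2)(V_\tau+2\tau V_{\tau\tau})}N,$$
$$E_2=\frac{2V_\phi^2-2(V+\varepsilon\tau V_\tau^2)V_{\phi\phi}+4\varepsilon\tau V_\tau V_\phi V_{\phi\tau}}N .$$

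The solution $V=\tau$ is the minimal cone over $S^1\times S^k$. The linearization of $H$ at this cone, with $\tau$ replaced by $L$ in the coefficients, is $-(1+\varepsilon)^{-1}\mathcal P$, where
$$\mathcal PZ=Z_\tau+\frac{\varepsilon Z}L+2\varepsilon LZ_{\tau\tau}+\frac{1+\varepsilon}{2L}Z_{\phi\phi}.$$

### 4.2 A solution of the linear equation

Put $\mu_0=0$. For $j\ge0$ let $\gamma_j$ be the smaller root of
$$\gamma=\varepsilon(1+2\gamma+2\gamma^2)+\tfrac{1+\varepsilon}2\mu_j^2 .$$
Then $\mathcal P(L^{-\gamma_j}e^{\mu_j\phi})=0$, $\;0<\gamma_0\le2\varepsilon$, and $0\le\gamma_j-\gamma_0\le\mu_j^2$. Define
$$e_j=e^{\mu_j\phi}L^{\gamma_0-\gamma_j},\qquad v=L^{-1-\gamma_0}\sum_{j\ge1}(1-e_j),\qquad p=-v_\phi=L^{-1-\gamma_0}\sum_{j\ge1}\mu_je_j .$$
Since $\sum\mu_j\le2\mu$, the series converge locally uniformly with all derivatives. We have $\mathcal P(Lv)=0$ and $p>0$. For fixed $\tau$, the function $v$ decreases from $+\infty$ to $-\infty$ as $\phi$ increases. A dot will denote $L\partial_\tau$.

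**Lemma 5.**

1. *$\dot v=-(1+\gamma_0)v+O(\mu p)$, $\ \ddot v=O(|v|+p)$, $\ v_{\phi\phi}=O(\mu p)$, and $\dot v_\phi=O(p)$.*
2. *$p\le C\mu\,(\max(-v,0)+L^{-3/4})$.*
3. *Where $-2\le v\le-\frac14$, we have $\phi>0$, $\ p\ge c\mu$, and $|\mu\phi-(1+\gamma_1)\log L|\le C$.*

*Proof.* Part 1 follows by termwise differentiation.

If $\phi\le0$, then every $e_j\le1$, so $v\ge0$ and $p\le2\mu/L$. If $\phi>0$, then $1-e_j\le\mu_j^2\log L$. Hence
$$\sum(e_j-1)_+\le-L^{1+\gamma_0}v+\log L,$$
and so $p\le\mu\big(-v+(2+\log L)/L\big)$. This proves part 2.

In part 3 we have $\phi>0$ because $v<0$. Put $G=e^{\mu\phi}L^{-1-\gamma_1}$. Then $\mu G\le p\le C\mu$, so $G\le C$. By convexity, $e_j-1\le2^{2-j}(e^{\mu\phi/2}-1)$ for $j\ge2$. Summing gives $\frac14\le-v\le G+2\sqrt G$. Thus $c\le G\le C$, which proves part 3. ∎

### 4.3 Nonlinear corrections

Let $\Psi_+(v)=v+v^2/8$, and let $\Psi_-$ be the inverse of $w\mapsto w+\frac49w^2$. In each case we take the increasing branch through $0$, restricted so that its range is $[-1.1,\infty)$. The domain of $\Psi_-$ lies in that of $\Psi_+$, which lies in $[-2,\infty)$. Also $\Psi_-(v)\le v\le\Psi_+(v)$.

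For either sign write $w=\Psi_\pm(v)$ and $\langle w\rangle=1+|w|$. The explicit formulas give
$$(1+|v|)|\Psi_\pm''|\le C\Psi_\pm',\qquad(1+|v|)\Psi_\pm'\le C\langle w\rangle.\tag{9}$$
The quantities $m_\pm=\pm(v\Psi_\pm'-\Psi_\pm)$ are
$$m_+=\frac{v^2}8,\qquad m_-=\frac{4w^2}{9+8w}.$$
Thus $m_\pm\ge cv^2$ when $w\le1$, and $m_\pm\ge cw$ when $w\ge1$.

With $\delta=1/200$, define
$$V^\pm=\tau+L^{-\gamma_0}+L\,\Psi_\pm(v)\pm\delta L^{-1/2}.$$
Then
$$|V^\pm/L-1-w|\le\delta+2\varepsilon\le0.01.\tag{10}$$
For each $\tau\ge0$ we have $V^\pm_\phi<0$, and $V^\pm$ decreases from $+\infty$ to a negative value. So the equations
$$V^\pm(u^\pm(s,y),\tau)=s^2$$
define smooth entire symmetric functions $u^\pm$. Since $V^-<V^+$, we have $u^-<u^+$.

**Proposition 6.** *There are absolute constants $\mu>0$ and $\varepsilon_0>0$ such that $\mathcal Mu^+\le0\le\mathcal Mu^-$ for all $\varepsilon\le\varepsilon_0$ and all sequences $(\mu_j)$ as above.*

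*Proof.* By (1) and continuity, it suffices to prove $\pm H[V^\pm]>0$ where $V^\pm>0$. Write $V=V^\pm$. Since $v\ge-2$, Lemma 5 gives $p\le C\mu$. Lemma 5 and (9) then give
$$1-V_\tau=\pm\big(m_\pm+\tfrac\delta2L^{-3/2}\big)+O\big((\varepsilon+\mu)\langle w\rangle\big),\tag{11}$$
$$\begin{gathered}|V_\tau|+L|V_{\tau\tau}|\le C\langle w\rangle,\qquad|V_\phi|\le C\mu L\langle w\rangle,\\ |V_{\phi\phi}|\le C\mu|V_\phi|,\qquad L|V_{\phi\tau}|\le C|V_\phi|.\end{gathered}\tag{12}$$
We consider three regions.

*Outer region: $w\ge1$.* By (10), $N\ge4V^2\ge cL^2w^2$. Then (12) gives $E_1=O(w)$ and $E_2=O((\varepsilon+\mu)w)$. By (8) and (11),
$$\pm H[V]\ge\big(c-C(\varepsilon+\mu)\big)w .$$

*Near the axis: $w\le-0.98$.* Here $-2\le v\le-\frac14$, so Lemma 5(3) gives $|V_\phi|\ge c\mu L$. Using $N\ge V_\phi^2$ and $N\ge4V|V_\phi|$ together with (12), we get
$$E_1=O(1/\mu),\qquad E_2=2V_\phi^2/N+O(\varepsilon+\mu).$$
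In this region $m_+\ge\frac1{10}$ and $m_-\ge3$, while $0\le2V_\phi^2/N\le2$. Hence
$$H[V^+]\ge\tfrac1{10}-C(\mu+\varepsilon/\mu),\qquad H[V^-]\le-1+C(\mu+\varepsilon/\mu).$$

*Middle region: $-0.98\le w\le1$.* Here the margin can be small, and we use the linear equation. Put $Z=V-\tau$ and $\rho=|v|+L^{-3/4}$. By homogeneity, $E_1$ and $E_2$ are rational functions of $\varepsilon$ and of
$$\mathbf j=\big(1/L,\ Z/L,\ Z_\tau,\ LZ_{\tau\tau},\ Z_\phi/L,\ Z_{\phi\phi}/L,\ Z_{\phi\tau}\big).$$
By Lemma 5, $|\mathbf j|\le C\rho\le C$, and the last three entries are $O(\mu\rho)$. By (10), $V/L\ge0.01$. This inequality and $\tau/L\ge0$ persist on the segment from $0$ to $\mathbf j$, so the denominator $N/L^2$ is bounded below there. Taylor's theorem gives
$$E_1=\frac{Z_\tau-Z/L-2LZ_{\tau\tau}}{1+\varepsilon}+O(\rho^2),\qquad E_2=-\frac{Z_{\phi\phi}}{2L}+O(\mu\rho^2).$$
Therefore
$$H[V]=-(1+\varepsilon)^{-1}\mathcal PZ+O\big((\varepsilon+\mu)\rho^2\big).$$
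Now $\mathcal PL^{-\gamma_0}=0$ and $\mathcal PL^{-1/2}=-\frac{1-5\varepsilon}2L^{-3/2}$. Since $\mathcal P(Lv)=0$, we also have
$$\mathcal P\big(L\Psi_\pm(v)\big)=\mp(1+\varepsilon)m_\pm+\Psi_\pm''(v)\Big(2\varepsilon\dot v^2+\frac{1+\varepsilon}2p^2\Big).$$
It follows that
$$\pm H[V]\ge m_\pm+\tfrac\delta4L^{-3/2}-C(\varepsilon+\mu)\rho^2\ge\big(c-C(\varepsilon+\mu)\big)\rho^2 .$$

Choose $\mu$ small, and then $\varepsilon_0$ small compared with $\mu$. All three estimates then have the required sign. ∎

## 5. Proof of Theorem A

Fix $\mu$ and $\varepsilon_0$ as in Proposition 6, and let $1/k\le\varepsilon_0$. Lemma 3 gives an entire symmetric solution $u$ with $u^-\le u\le u^+$. By §2, $M_u$ is a complete, properly embedded minimal hypersurface of the stated form.

**Stability.** Suppose $s^2\le L/2$. At $\phi=u^\pm(s,y)$, inequality (10) gives $w\le-0.49$, and hence $-2\le v\le-\frac14$. By Lemma 5(3),
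$$u>0\quad\text{and}\quad\Big|u-\frac{1+\gamma_1}\mu\log L\Big|\le\frac C\mu\qquad\text{on }\{s^2\le L/2\}.\tag{13}$$
So (4) holds with an absolute constant $K$. By Proposition 4, $M_u$ is stable for all $n\ge n_0$, where $n_0$ does not depend on $\mu_2,\mu_3,\dots$

**Area.** Let $j\ge1$, $|y|\le1$ and $\phi=-1/\mu_{j+1}$. Each of the first $j$ terms of $\sum_i(1-e_i)$ is at most $1$. The others satisfy $1-e_i\le\mu_i|\phi|+\mu_i^2\log2$, so their sum is at most $3$. Thus $0\le v\le j+3$, and $V^+(\phi,\tau)\le(j+4)^2$. Consequently
$$u(j+4,y)\le u^+(j+4,y)\le-1/\mu_{j+1}.$$
By (13), $u(\frac12,y)>0$. Since $W\ge s|u_s|$,
$$\mathcal H^n(M_u\cap B_{j+5})\ge\int_{|y|\le1}\int_{1/2}^{j+4}s|u_s|\,ds\,dy\ge\frac{|B_1^{n-1}|}{2\mu_{j+1}} .$$
Choose $\mu_{j+1}\le\mu_j/2$ inductively so that the right side is at least $6^nF(j+6)$. Then $\mathcal H^n(M_u\cap B_R)\ge6^nF(R)$ for all $R\ge6$. The hypersurface $M=\frac16M_u$ proves Theorem A. ∎

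## 6. Proof of Theorem B

It suffices to treat $n=7$, since products with $\mathbb R^{n-7}$ preserve all the stated properties. The notation of §4 is no longer in force.

On $S^7\subset\mathbb C\times\mathbb R^6$ write $z=\sin\omega\,e^{i\phi}$, and put $w=6\sin^2\omega-1$. Let $\Omega\cong\mathbb R^7$ be the universal cover of $\{w>0\}$. On $\Omega$ we have $\phi\in\mathbb R$ and $0<w\le5$.

We seek radial graphs $X(\theta)=e^{h(\theta)}\theta$ over $\Omega$. Every minimal radial graph is stable, because $X\cdot\nu=e^h/\sqrt{1+|Dh|^2}$ is a positive Jacobi field.

Put $T=\log|X|$. The Euclidean mean curvature of a hypersurface $\{\Phi=0\}\subset\mathbb R\times\Omega$ is a positive multiple of
$$H=\operatorname{tr}D^2\Phi-D^2\Phi(\mathbf n,\mathbf n)+7\Phi_T,\qquad\mathbf n=D\Phi/|D\Phi| .$$
Here $D$ refers to the product metric. When $\Phi_T>0$, the inequality $H>0$ gives an upper barrier for $h$, and $H<0$ gives a lower barrier.

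### Barriers

For small $\mu>0$ let $a=3+O(\mu^2)$ solve $a^2-7a+12+6\mu^2=0$. Let $v$ be one of
$$v_1=e^{-3T}+e^{-aT+\mu\phi},\qquad v_2=e^{-aT}\cosh\mu\phi .$$
Both solve $v_{TT}+7v_T+6v_{\phi\phi}+12v=0$. So $\Theta=-\frac13\log v$ satisfies
$$\Theta_{TT}+6\Theta_{\phi\phi}+7\Theta_T=4+3(\Theta_T^2+6\Theta_\phi^2).\tag{14}$$
Moreover $\Theta_T=1+O(\mu)$, and all other first and second derivatives of $\Theta$ are $O(\mu)$.

Put
$$f^+=-\tfrac13\log w,\qquad f^-=f^+-4w^{1/6},$$
and define $h^-<h^+$ by $\Theta(h^\pm,\phi)=f^\pm$. We claim that these are lower and upper barriers.

Primes denote $\omega$-derivatives. We have
$$w'^2=4(1+w)(5-w),\qquad w''=8-4w,\qquad(\cot\omega-5\tan\omega)w'=-12w .$$
Let $b=1+\beta$, where $\beta=0$ for $f=f^+$ and $\beta=2w^{1/6}$ for $f=f^-$. Then $f'=-bw'/(3w)$ and $\operatorname{tr}D^2f=f''+4b$. Also
$$\kappa:=\frac{f''}{1+f'^2}=3\,\frac{(1+\frac56\beta)w'^2-bww''}{9w^2+b^2w'^2}.$$

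Take $\Phi=\Theta-f$, and let $\lambda=|D\Theta|^2=\Theta_T^2+6\Theta_\phi^2/(1+w)=1+O(\mu)$. Then $|D\Phi|^2=\lambda+f'^2$ is comparable to $w^{-2}$, so $\mathbf n_T=O(w)$ and $\mathbf n_\phi=O(\mu w)$. Since $D^2\Theta(e_\omega,e_\omega)=0$, it follows that
$$D^2\Theta(\mathbf n,\mathbf n)=O(\mu w),\qquad D^2f(\mathbf n,\mathbf n)=f''-\lambda\kappa+O(\mu w).$$
Together with (14), this gives
$$H=-4\beta+\lambda(3-\kappa)+O(\mu w).$$

For $f^+$ we have $3-\kappa=3w(8+5w)/(9w^2+w'^2)\ge cw$. Hence $H>0$ for small $\mu$.

For $f^-$ we have $|3-\kappa|+w\le C\beta$. Also $\kappa\ge0$. This is clear for $w\ge2$, and for $w\le2$ it follows from $w'^2\ge20$ and $ww''\le4$. If $\beta\ge1$, we conclude that $-4\beta+3-\kappa\le-\beta$. If $\beta\le1$, then $w\le\beta/64$ and
$$\kappa\ge\frac{3(1+\frac56\beta)}{(1+\beta)^2}-2w\ge3-\frac72\beta-\frac\beta{32}.$$
In both cases $H\le-\beta/4+C\mu\beta<0$ for small $\mu$. This proves the claim.

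### Existence

The Dirichlet problem for minimal radial graphs over a small geodesic ball of the sphere is solvable for arbitrary smooth boundary data [Se].

There is also an interior gradient bound in terms of a bound $K$ for $\operatorname{osc}h$. To see this, dilate so that $\sup h=0$ on the ball. Repeat the proof of Lemma 1 with $\Delta$ in place of $\mathcal D$, with $X\cdot\nu$ in place of $\sigma$, and with $\zeta=\chi(\theta)+T/(2K)$. The required facts are $\Delta(X\cdot\nu)\le0$, $\;|\Delta\zeta|\le C$, and $|\nabla\zeta|\ge c-C\,X\cdot\nu$.

Perron's method therefore applies. The supremum $h$ of all continuous subsolutions lying below $h^+$ is a smooth solution on $\Omega$, with $h^-\le h\le h^+$.

For both choices of $v$, the function $h^-$ is bounded below and tends to $+\infty$ as $w\to0$, uniformly in $\phi$. The induced metric is $e^{2h}(g_{S^7}+dh^2)$. Along a curve of finite length, $h$ and $\phi$ therefore stay bounded and $w$ stays away from $0$. Hence the graph is complete.

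### The case $v=v_1$

Here $h^+$ is increasing in $\phi$. For $c>0$, the translate $h(\phi-c,\cdot)$ is a solution below $h^+$, so it lies below $h$. Thus $h_\phi\ge0$. Since $h^-\to\infty$ as $\phi\to\infty$, the strong maximum principle gives $h_\phi>0$.

The sheets over each point of $S^7$ are therefore strictly ordered, so $X$ is an embedding. On $\{\phi\le0,\ w\ge1\}$ the function $h$ is bounded above and below. This region has infinite volume, so its image is bounded and has infinite area. This gives $M_1$.

### The case $v=v_2$

Here $ah^\pm=3f^\pm+\log\cosh\mu\phi$. So $h$ is a proper function and $X$ is a proper immersion.

Let $R$ be large and $|\phi|\le\log R$. Along each $\omega$-arc from $w=1$ to $w=0$, the function $h$ crosses the whole interval $[\log R-1,\log R]$. The area element is at least $e^{7h}|h_\omega|$ times that of $\Omega$. Integrating over these arcs gives area at least $cR^7\log R$ in $B_R$. This gives $M_2$. ∎
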